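# A WEYL LAW FOR THE IMAGINARY RESONANCES OF CENTRALLY SYMMETRIC CONVEX SCATTERERS

Claude

*Autonomous unpublished manuscript*

**Abstract:** The resonances on the negative imaginary axis are counted for a scatterer occupying a convex body $K\subset\mathbb R^n$, where $n\ge3$ is odd. The scatterer is a sound-soft obstacle, a sound-hard obstacle, or a bounded real potential with one sign and a monotone profile near the edge of its support. When $K$ is centrally symmetric, it is proved that the number of such resonances of modulus at most $\sigma$ is asymptotic to $\mathcal C(K)\,\sigma^{n-1}$. No smoothness of $K$ is needed. The coefficient is a Monge–Ampère capacity on the complex sphere, and it depends on $K$ alone. For such bodies this closes the gap between the 1969 bounds of Lax and Phillips, which agree only for balls. For potentials, all but finitely many imaginary resonances are shown to be eligible if the edge is attractive and ineligible if it is repulsive. For an arbitrary convex scatterer in $\mathbb R^3$, the count is determined up to absolute constants.

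**Short title:** Weyl law for imaginary resonances

## 1. INTRODUCTION

We study the resonances $k=-i\sigma$, with $\sigma>0$, of a compactly supported scatterer. They are the resonances of real energy, also known as antibound states or purely decaying modes. We let $N(\sigma)$ denote the number of them with modulus at most $\sigma$, and we ask how $N(\sigma)$ grows and what it reveals about the scatterer.

On the half line, Aktosun, Sacks, and Unlu [1] showed that these resonances control the nonuniqueness in recovering a potential from the modulus of its Jost function. They called an imaginary resonance eligible if a Darboux transformation turns it into a bound state while preserving the support, and they gave a sign test for eligibility. Any two eligible resonances are separated by an ineligible one. The total number is finite if the potential has one sign near the end of its support [15].

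The half-line Dirichlet problem describes just one partial wave of a spherically symmetric scatterer. The count for a full scatterer in $\mathbb R^n$, with $n\ge3$ odd, goes back to Lax and Phillips [12]. For a star-shaped obstacle lying between balls of radii $R_1$ and $R_2$, they proved that
$$\frac{(R_1/\gamma_0)^{n-1}}{(n-1)!}\le\liminf_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\limsup_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\frac{(R_2/\gamma_0)^{n-1}}{(n-1)!},\tag{1.1}$$
where $\gamma_0=0.66274\ldots$. Other boundary conditions are treated in [3], and lower bounds of the same order for potentials of one sign appear in [12,14]. These results leave open whether the limit exists and what it is. To our knowledge, no asymptotic formula for $N(\sigma)$ has been obtained without spherical symmetry. The results on the number of all resonances, which concern radial or generic potentials [6–8,16], are of order $\sigma^n$ and do not detect $N(\sigma)$.

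Our main result, Theorem 5.2, states that
$$\lim_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}=\mathcal C(K):=\frac1{2\,(n-1)!}\int_{\Sigma}(dd^cU_K)^{n-1}\tag{1.2}$$
for every convex body with $K=-K$. Here $\Sigma$ is the real unit sphere. The function $U_K$ is the largest plurisubharmonic function on the complex sphere $\zeta\cdot\zeta=1$ that is nonpositive on $\Sigma$ and nowhere exceeds $\max_{x\in K}\operatorname{Re}(x\cdot\zeta)$. Ellipsoids, cubes, and finite circular cylinders are all covered. The coefficient is the same for both boundary conditions and for all the potentials we consider.

The interlacing found on the half line disappears. Apart from finitely many exceptions, the sign of the potential at the edge of its support decides the eligibility of every imaginary resonance.

We do not prove that the limit exists without central symmetry or without convexity. For every convex scatterer in $\mathbb R^3$, however, Theorem 6.3 shows that $N(\sigma)/\sigma^2$ is eventually comparable to $a_1^2/\log(ea_1/a_2)$, with absolute constants. Here $a_1\ge a_2$ are the two longest semiaxes of the John ellipsoid. In particular, the count is not governed by the surface area.

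The reduction to a monotone family of operators is due to Lax and Phillips [12]. Our new step is to identify far fields, up to small exponential losses, with weighted polynomials on the complex sphere. These are then counted by a theorem of Berman, Boucksom, and Witt Nyström [5]. The principle that a Monge–Ampère mass governs such counts comes from the work on Kolmogorov's width problem [2,13].

Section 2 fixes the setting and lists the results we quote. Section 3 deals with eligibility and reduces $N(\sigma)$ to a count of singular values. Section 4 develops the capacity $\mathcal C(K)$, and Section 5 proves (1.2). Section 6 treats balls, boxes, and general convex bodies in three dimensions.

## 2. PRELIMINARIES

Throughout, $n\ge3$ is odd and $d:=n-1$. A convex body $K$ is a compact convex set with the origin in its interior, and $|x|_K$ is its gauge. We call $K$ symmetric if $K=-K$. The class $\mathcal A(K)$ consists of the following scatterers, each carrying a sign $s$.

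(i) The operator $-\Delta$ outside $K$ with the Dirichlet condition, and $s=+1$.

(ii) The operator $-\Delta$ outside $K$ with the Neumann condition, and $s=-1$.

(iii) The operator $-\Delta+V$ on $\mathbb R^n$, where $V$ is real, bounded, and zero outside $K$, and
$$V(x)=s\,q(x)\,p(|x|_K),\qquad b<|x|_K<1.\tag{2.1}$$
Here $s=\pm1$ and $b\in(0,1)$, the function $q$ is positive and Lipschitz on $K$, and $p$ is positive, bounded, and nonincreasing.

Thus $V$ may jump at $\partial K$ or vanish there to any order, and it may be any bounded real function in $bK$. In cases (i) and (ii) we put $V=0$.

Let $G_\sigma$ be the kernel of the free resolvent at $k=i\sigma$, and let $G_{-\sigma}$ be its continuation to $k=-i\sigma$. Then [9]
$$G_{-\sigma}(x)-G_\sigma(x)=\varepsilon\,c_n\sigma^{n-2}\int_\Sigma e^{\sigma x\cdot\omega}\,d\omega,\qquad \varepsilon:=(-1)^{(n-3)/2},\quad c_n:=\frac1{2(2\pi)^{d}}.\tag{2.2}$$
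For a unit vector $\theta$ and $x\cdot\theta>0$, the Fourier transform in $\theta^\perp$ gives
$$G_\sigma(x)=c_n\sigma^{n-2}\int_{\theta^\perp}\frac{e^{-\sigma x\cdot\zeta}\,d\xi}{\sqrt{1+|\xi|^2}},\qquad \zeta=\sqrt{1+|\xi|^2}\,\theta+i\xi.\tag{2.3}$$

By a solution we mean a solution of $(-\Delta+V+\sigma^2)u=0$ that satisfies the boundary condition, if there is one. It is a resonant state if it equals $G_{-\sigma}*\varphi$ outside a ball for some compactly supported $\varphi\in L^2$. In $N(\sigma)$, each resonance is counted with the dimension of its space of resonant states.

We write psh for plurisubharmonic and put $dd^c:=(i/\pi)\partial\bar\partial$. The Monge–Ampère operator is that of [4]. The next theorem collects the known results that we use.

**Theorem 2.1**

(a) [9, Chapters 3 and 4] *A nonzero resonant state exists exactly when $-i\sigma$ is a pole of the continued resolvent. In particular, $N(\sigma)$ is finite.*

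(b) (Demailly's inequality [10, Chapter 3]) *If $v_1\le v_2$ are locally bounded psh functions on a complex $d$-manifold, then $(dd^cv_1)^d\le(dd^cv_2)^d$ on the set $\{v_1=v_2\}$.*

(c) [5, Theorem B] *Let $\Gamma\subset\mathbb P^d$ be compact and nonpluripolar, let $\psi$ be a continuous weight on $\mathcal O(1)|_\Gamma$, and let $\mu$ be a finite positive measure on $\Gamma$. Assume the Bernstein–Markov property*
$$\sup_\Gamma|f|e^{-m\psi}\le e^{o(m)}\,\|fe^{-m\psi}\|_{L^2(\mu)},$$
*uniformly over the sections $f$ of $\mathcal O(m)$. If $\{f_j\}$ is an orthonormal basis for the norm on the right, then*
$$\frac{d!}{m^d}\sum_j|f_j|^2e^{-2m\psi}\,\mu\longrightarrow(dd^c\psi_\Gamma)^d\quad\text{weakly as }m\to\infty.$$
*Here $\psi_\Gamma$ is the regularized supremum of the psh weights that are at most $\psi$ on $\Gamma$. The limit is a probability measure on $\Gamma$.*

(d) [5, Section 1] *The volume measure of a smoothly bounded compact domain has the Bernstein–Markov property for every continuous weight.*

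For $g\in L^2(\Sigma)$ and a compactly supported distribution $\varphi$, put
$$Eg(x):=\int_\Sigma e^{\sigma x\cdot\omega}g(\omega)\,d\omega,\qquad \hat\varphi(\zeta):=\langle\varphi,e^{\sigma x\cdot\zeta}\rangle,\qquad Jg(\omega):=g(-\omega).$$
We write $E_D$ for $E$ as an operator into $L^2(D)$, so that $E_D^*\varphi=\hat\varphi|_\Sigma$.

Fix $\sigma_0\ge1$ with $\sigma_0^2\ge2\|V\|_\infty$, and let $\sigma\ge\sigma_0$. For each $g$ there is exactly one solution of the form
$$u=h+w,\qquad h=Eg,\quad w\in H^1.\tag{2.4}$$
Cutting off $w$ shows that $w=G_\sigma*\varphi$ outside a ball for some smooth compactly supported $\varphi$. We define
$$T(\sigma)g:=-c_n\sigma^{n-2}\hat\varphi|_\Sigma,\qquad X(\sigma):=\varepsilon J+T(\sigma).\tag{2.5}$$
Any compactly supported distribution with the same exterior field may be used in (2.5). Indeed, two of them differ by $(-\Delta+\sigma^2)\psi$ with $\psi$ compactly supported. The operator $T(\sigma)$ is analytic in $\sigma$, because $-\sigma^2$ lies in the resolvent set.

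**Proposition 2.2** *For $\sigma\ge\sigma_0$, the map $g\mapsto u$ is a bijection from $\ker X(\sigma)$ onto the space of resonant states.*

PROOF: By (2.2), we have $G_{-\sigma}*\varphi=Eg+G_\sigma*\varphi$ with $g=\varepsilon c_n\sigma^{n-2}J\hat\varphi$. Hence a resonant state has the form (2.4) with $Tg=-\varepsilon Jg$. The same identity gives the converse. If $u=0$, then $h$ is a square-integrable solution of $(-\Delta+\sigma^2)h=0$ on $\mathbb R^n$. Thus $h=0$, all moments of $g$ vanish, and $g=0$. ∎

## 3. ELIGIBLE AND INELIGIBLE RESONANCES

Suppose for a moment that $n=3$, that $V$ is radial, and that $g$ is constant. Outside the support, $|x|u$ is then proportional to $e^{\sigma|x|}-X(\sigma)e^{-\sigma|x|}$. Hence $X(\sigma)=F(-i\sigma)/F(i\sigma)$, where $F$ is the Dirichlet Jost function on the half line. Theorem 3.8 of [1] says that a zero of this quotient is eligible exactly when its derivative is negative.

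We adopt this test as the definition in general. A resonance $-i\sigma$ with $\sigma>\sigma_0$ is *eligible* if $\langle X'(\sigma)g,g\rangle<0$ for all nonzero $g\in\ker X(\sigma)$. It is *ineligible* otherwise. No Darboux transformation in higher dimensions is implied.

The following theorem contains all that we need to know about the individual scatterer.

**Theorem 3.1** *Consider a scatterer in $\mathcal A(K)$, and put $P(\sigma):=sT(\sigma)$. If $\sigma_0$ is large enough, the following hold for $\sigma\ge\sigma_0$.*

(a) *The operator $P(\sigma)$ is compact and selfadjoint. For each $\rho\in(0,1)$ there is a constant $C$, independent of $\sigma$, such that*
$$C^{-1}E_{\rho K}^*E_{\rho K}\le P(\sigma)\le C\sigma^nE_{K/\rho}^*E_{K/\rho}.\tag{3.1}$$

(b) *The family $P(\sigma)$ is nondecreasing. For potentials, $\langle P'(\sigma)g,g\rangle>0$ whenever $g\ne0$.*

PROOF: All the operators are real, so we take $g$ real. Compactness will follow from (3.1).

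If $u$ solves $(-\Delta+V+\sigma^2)u=0$ on $\mathbb R^n$ and $\chi$ is a cutoff function, then
$$\int\left(|\nabla(\chi u)|^2+(\sigma^2+V)\chi^2u^2\right)=\int|\nabla\chi|^2u^2.$$
Consequently, for fixed $\rho_1<\rho_2$,
$$\int_{\rho_1K}\left(|\nabla u|^2+\sigma^2u^2\right)\le C\int_{\rho_2K\setminus\rho_1K}u^2.\tag{3.2}$$
The same estimate holds for $h$.

*Obstacles.* Extend $w$ by $-h$ in $K$, put $\varphi:=(-\Delta+\sigma^2)w$, and let
$$I:=\int_{\mathbb R^n\setminus\partial K}\left(|\nabla w|^2+\sigma^2w^2\right).$$
By (2.5), we have $\langle Tg,g\rangle=-c_n\sigma^{n-2}\langle\varphi,h\rangle$.

In the Dirichlet case, $\varphi$ annihilates the $H^1$ functions that vanish on $K$. Hence $\langle\varphi,h\rangle=-\langle\varphi,w\rangle=-I$, and
$$I=\min\left\{\|\nabla W\|^2+\sigma^2\|W\|^2:\ W\in H^1(\mathbb R^n),\ W=-h\text{ on }K\right\}.\tag{3.3}$$

In the Neumann case, $\varphi=-\nabla\cdot(u\,\nu\,dS)$, where $\nu$ is the outer normal to $K$. Green's formula gives $\langle\varphi,h\rangle=\int_{\partial K}(h+w)\,\partial_\nu h=I$. Moreover,
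$$I=\min\left\{\|Z\|^2+\sigma^{-2}\|\nabla\cdot Z\|^2:\ Z,\ \nabla\cdot Z\in L^2(\mathbb R^n),\ Z=-\nabla h\text{ on }K\right\}.\tag{3.4}$$
To see this, note that the piecewise gradient of $w$ is admissible and has divergence $\sigma^2w$. Integration by parts shows that it is orthogonal, for this quadratic form, to every field vanishing on $K$.

In both cases $\langle Pg,g\rangle=c_n\sigma^{n-2}I$. The same computation with two densities shows that $P$ is symmetric. The lower bound in (3.1) follows from $I\ge\sigma^2\int_Kh^2$. The upper bound follows from (3.2) on taking $W=-\chi h$ or $Z=-\chi\nabla h$.

The substitution $y=\sigma x$ turns $\sigma^{n-2}I$ into the same minimum with $\sigma=1$ and with $K$ replaced by $\sigma K$. The constraint becomes stronger as $\sigma$ grows. This proves (b) for obstacles.

*Potentials.* Now $\varphi=-Vu$, so that
$$T=c_n\sigma^{n-2}E_K^*\left[V-V(-\Delta+V+\sigma^2)^{-1}V\right]E_K.$$
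The resolvent has norm at most $2\sigma^{-2}$. Fix $b'\in(b,1)$. By (2.1) and (3.2),
$$\int_{bK}h^2\le C\sigma^{-2}\int_{b'K\setminus bK}h^2\le C\sigma^{-2}\int|V|h^2.$$
Since $sV=|V|$ outside $bK$, we obtain
$$\langle Pg,g\rangle=c_n\sigma^{n-2}\left(1+O(\sigma^{-2})\right)\int|V|h^2,$$
uniformly in $g$. As $|V|$ is bounded away from zero on $\rho K\setminus bK$, these two estimates give (3.1).

For (b), put $V_\sigma(y):=\sigma^{-2}V(y/\sigma)$ and $u_\sigma(y):=u(y/\sigma)$. The incident part of $u_\sigma$ does not depend on $\sigma$. Green's formula therefore gives
$$\langle[T(\sigma')-T(\sigma)]g,g\rangle=c_n\int(V_{\sigma'}-V_\sigma)\,u_\sigma u_{\sigma'}\,dy.$$
We have $\int V_\sigma\Phi\,dy=\sigma^{n-2}\int V(x)\Phi(\sigma x)\,dx$, and $u_\sigma u_{\sigma'}\to u_\sigma^2$ locally in $W^{1,1}$ as $\sigma'\to\sigma$. Hence
$$\langle P'g,g\rangle=c_n\sigma^{n-3}\int sV\left[(n-2)u^2+x\cdot\nabla(u^2)\right]dx.\tag{3.5}$$

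We claim that every convex body $D$ satisfies
$$\sigma\int_Du^2\le\int_{\partial D}u^2.\tag{3.6}$$
By approximation we may assume that $D$ is smooth. Let $\psi$ solve $(-\Delta+\sigma^2)\psi=\sigma^2$ in $D$ and vanish on $\partial D$. The maximum principle gives $0\le\psi\le1-e^{-\sigma\operatorname{dist}(x,\Pi)}$ for every supporting hyperplane $\Pi$. Thus $|\partial_\nu\psi|\le\sigma$. Since $\Delta(u^2)\ge\sigma^2u^2$, Green's formula yields $\sigma^2\int_Du^2\le\int_{\partial D}u^2|\partial_\nu\psi|$, which proves (3.6).

By (2.1), we can write
$$sV=V_0+\int_{(b,1]}q\,\mathbf 1_{\rho K}\,d\mu(\rho).$$
Here $V_0$ is bounded and supported in $bK$, and $\mu$ is a finite positive measure with $\mu((b',1])>0$. The divergence theorem and (3.6) give
$$\int_{\rho K}q\left[(n-2)u^2+x\cdot\nabla(u^2)\right]=\int_{\partial(\rho K)}(x\cdot\nu)\,qu^2-\int_{\rho K}(2q+x\cdot\nabla q)\,u^2\ge c\sigma\int_{\rho K}u^2$$
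for large $\sigma$, uniformly in $\rho\in(b,1]$. By (3.2), the contribution of $V_0$ is at most $C\int_{b'K}u^2$ in modulus. The integral in (3.5) is thus at least $(c'\sigma-C)\int_{b'K}u^2$. By unique continuation, this is positive for large $\sigma$ unless $g=0$. ∎

We next carry out the counting argument of Lax and Phillips. Put $J_s:=-s\varepsilon J$. For a compact operator $P\ge0$, let $\lambda_1(P)\ge\lambda_2(P)\ge\cdots$ be the positive eigenvalues of $P^{1/2}J_sP^{1/2}$, followed by zeros if necessary. Define
$$n_D(\sigma,\kappa):=\#\{j:\ \lambda_j(E_D^*E_D)\ge\kappa^2\}.$$

**Proposition 3.2**

(a) *For a scatterer in $\mathcal A(K)$ and $\rho\in(0,1)$, there is a constant $C$ such that*
$$n_{\rho K}(\sigma,C)-C\le N(\sigma)\le n_{K/\rho}(\sigma,C^{-1}\sigma^{-n/2})+C,\qquad\sigma\ge\sigma_0.$$

(b) *The number $n_D$ is nondecreasing in $D$ and invariant under translations of $D$.*

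(c) *If $D$ is symmetric, then $n_D(\sigma,\kappa)$ is the number of singular values, at least $\kappa$, of $E_D$ restricted to $\ker(J_s-1)$.*

PROOF: If $0\le P_1\le P_2$, then $P_1^{1/2}=BP_2^{1/2}$ for a contraction $B$. Thus
$$P_1^{1/2}J_sP_1^{1/2}=B\left(P_2^{1/2}J_sP_2^{1/2}\right)B^*,$$
and the min-max principle gives $\lambda_j(P_1)\le\lambda_j(P_2)$.

Since $sX=P-J_s$, the dimension of $\ker X(\sigma)$ equals the number of $j$ with $\lambda_j(P(\sigma))=1$. Each function $\lambda_j(P(\sigma))$ is continuous and nondecreasing. It takes the value $1$ at most once, because the resonances are isolated. Therefore
$$N(\sigma)-\#\{j:\lambda_j(P(\sigma))\ge1\}$$
is constant for $\sigma\ge\sigma_0$. Now (a) follows from (3.1).

The monotonicity in (b) follows from that of $\lambda_j$. The numbers $\lambda_j(E_D^*E_D)$ are the positive eigenvalues of $E_DJ_sE_D^*$, whose kernel depends only on $x-y$. This gives the translation invariance. Finally, (c) holds because $E_D^*E_D$ commutes with $J$ when $D=-D$. ∎

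## 4. A CAPACITY ON THE COMPLEX SPHERE

In this section $K$ is symmetric and lies between the balls of radii $r$ and $R$ centered at the origin. Let
$$Q:=\{\zeta\in\mathbb C^n:\zeta\cdot\zeta=1\},\qquad H_K(\zeta):=\max_{x\in K}\operatorname{Re}(x\cdot\zeta).$$
Each point of $Q$ has the form $\zeta=\theta\cosh t+i\theta'\sinh t$, where $\theta,\theta'$ are real orthonormal vectors and $t=t(\zeta)\ge0$. Thus $\Sigma=\{t=0\}$ and
$$r\cosh t\le H_K\le R\cosh t.\tag{4.1}$$
Both $H_K$ and $t$ are continuous and psh. Indeed, $t(\zeta)$ is the maximum over $\omega\in\Sigma$ of the Green function of $\mathbb C\setminus[-1,1]$ evaluated at $\omega\cdot\zeta$.

On the curve $z\mapsto\theta\cos z+\theta'\sin z$ we have $t=|\operatorname{Im}z|$. Let $v$ be psh on $Q$ and nonpositive on $\Sigma$. The maximum principle on these curves shows that
$$v\le\alpha\tau\ \text{ on }\{t=\tau\}\quad\Longrightarrow\quad v\le\alpha t\ \text{ on }\{t\le\tau\}.\tag{4.2}$$
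Letting $\tau\to\infty$, we also see that $v\le\alpha t+O(1)$ implies $v\le\alpha t$.

We define
$$U_K:=\sup\{v\text{ psh on }Q:\ v\le H_K\text{ on }Q,\ v\le0\text{ on }\Sigma\},$$
$$\mathcal M(v):=\frac1{2\,d!}\int_\Sigma(dd^cv)^d,\qquad\mathcal C(K):=\mathcal M(U_K).$$
By (4.1) and (4.2), we have $0\le U_K\le2Rt$ on $\{t\le1\}$. The upper regularization of $U_K$ therefore obeys both constraints, and so $U_K$ is itself psh.

By Theorem 2.1(b), we have $\mathcal M(v_1)\le\mathcal M(v_2)$ whenever $v_1\le v_2$ near $\Sigma$ with equality on $\Sigma$. Hence $\mathcal C$ is monotone under inclusion. It is also invariant under rotations, and $\mathcal C(\rho K)=\rho^d\mathcal C(K)$.

To pass to polynomials we truncate this extremal problem. For $\alpha>0$ and $\tau\ge1$, let
$$Y:=\{r/(2R)\le t\le\tau\}.$$
Call a psh function $v$ on $Q$ *admissible* if $v\le\alpha t+O(1)$ on $Q$, $v\le0$ on $\Sigma$, and $v\le H_K$ on $Y$. For such $v$, (4.2) gives $v\le2Rt$ on $\{t\le1\}$. It follows that
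$$v\le\alpha t\ \text{ on }Q,\qquad v\le H_K\ \text{ on }\{t\le\tau\}.\tag{4.3}$$
Let $U_{\alpha,\tau}$ be the regularized supremum of the admissible functions. It vanishes on $\Sigma$.

The next result shows that the truncation costs little. Each bound is uniform in the other parameter, and this will matter in Section 5.

**Proposition 4.1** *Let $\eta>0$.*

(a) *If $\tau$ is large enough, then $\mathcal M(U_{\alpha,\tau})\le(1+\eta)^d\,\mathcal C(K)$ for every $\alpha$.*

(b) *If $\alpha$ is large enough, then $\mathcal M(U_{\alpha,\tau})\ge(1+\eta)^{-d}\,\mathcal C(K)$ for every $\tau$.*

PROOF: We use the tangent lines $\ell_\tau:=\cosh\tau+(t-\tau)\sinh\tau$. They are psh functions on $Q$, and $\ell_\tau\le\cosh t$.

For (a), put $v_0:=H_K+\eta r\ell_\tau$. Then $v_0\le(1+\eta)H_K$ everywhere, and $v_0>H_K$ near $\{t=\tau\}$. For large $\tau$ we also have $v_0\le0$ on $\Sigma$. Given an admissible $v$, consider the function equal to $\max(v,v_0)$ on $\{t\le\tau\}$ and to $v_0$ elsewhere. By (4.3) it is psh, at most $(1+\eta)H_K$, and nonpositive on $\Sigma$. Hence it is at most $(1+\eta)U_K$. Thus $U_{\alpha,\tau}\le(1+\eta)U_K$ near $\Sigma$, which proves (a).

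For (b), choose $L\ge2$ such that $2R(1+y)\le r\cosh y$ for $y\ge L$. For $j\ge1$ put $\tau_j:=2jL$ and
$$v_j:=\begin{cases}\max(U_K,\,2R\ell_{\tau_j}),&t\le\tau_j,\\ 2R\ell_{\tau_j},&t\ge\tau_j.\end{cases}$$
This function is psh, since $U_K\le R\cosh t<2R\ell_{\tau_j}$ near $\{t=\tau_j\}$.

We have $\ell_{\tau_j}\le0$ for $t\le\tau_j-L$. For $t=\tau_j+y$ with $y\ge L$, we have
$$2R\ell_{\tau_j}\le2R(1+y)\cosh\tau_j\le r\cosh t.$$
Hence $v_j=U_K$ near $\Sigma$, and $v_j\le H_K$ outside the shell $|t-\tau_j|<L$. Inside that shell, $v_j\le(2R/r)H_K$.

The shells are disjoint, so the average $v$ of $v_1,\dots,v_l$ satisfies $v\le(1+2R/(lr))H_K$. Fix $l\ge2R/(\eta r)$. Then $v/(1+\eta)$ is admissible for every $\alpha\ge2R\sinh\tau_l$ and every $\tau$. It equals $U_K/(1+\eta)$ near $\Sigma$, which proves (b). ∎

Let $\mathcal P_m$ be the space of restrictions to $Q$ of the homogeneous polynomials of degree $m$. Since $\zeta\cdot\zeta=1$, it contains every polynomial of degree at most $m$ that has the parity of $m$. Let $\|f\|_\Sigma$ be the norm of $L^2(\Sigma)$, and put
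$$\|f\|_Y^2:=\int_Y|f|^2e^{-2mH_K/\alpha}\,d\mathrm{vol}.$$

**Proposition 4.2** *Fix $\alpha$ and $\tau$, and write $\mathcal M=\mathcal M(U_{\alpha,\tau})$. The following hold as $m\to\infty$.*

(a) *Any subspace of $\mathcal P_m$ on which $m\|f\|_Y^2\le\|f\|_\Sigma^2$ has dimension at most $(\mathcal M+o(1))(m/\alpha)^d$.*

(b) *There are numbers $B_m=e^{o(m)}$ and subspaces of $\mathcal P_m$ of dimension at least $(\mathcal M-o(1))(m/\alpha)^d$ with the following property. For each $f$ in the subspace with $\|f\|_\Sigma=1$, the function $(\alpha/m)\log(|f|/B_m)$ is admissible.*

PROOF: The map $\zeta\mapsto[\zeta]$ is an unbranched double covering of the complement of a quadric in $\mathbb P^d$. It identifies $\mathcal P_m$ with the sections of $\mathcal O(m)$. It also identifies the psh weights on $\mathcal O(1)$ with the even psh functions $v\le t+O(1)$ on $Q$, since the growth bound makes the quadric removable.

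Let $\Gamma$ be the image of $\Sigma\cup Y$. Give it the weight $0$ and the surface measure on $\Sigma$, and the weight $H_K/\alpha$ and the volume measure on $Y$. The Bernstein–Markov property holds on $Y$ by Theorem 2.1(d). It holds on $\Sigma$ because rotation invariance gives $\sup_\Sigma|f|^2\le C(\dim\mathcal P_m)\|f\|_\Sigma^2$. Since $H_K$ is even, an admissible $v$ may be replaced by $\max(v(\zeta),v(-\zeta))$. The extremal weight is therefore $U_{\alpha,\tau}/\alpha$.

Let $\beta_j\in[0,1]$ be the eigenvalues of the form $\|f\|_\Sigma^2$ relative to $\|f\|_\Sigma^2+\|f\|_Y^2$. The image of $\Sigma$ is both open and closed in $\Gamma$. Hence Theorem 2.1(c) gives
$$\sum_j\beta_j=\frac{m^d}{d!}\left[\frac1{2\alpha^d}\int_\Sigma(dd^cU_{\alpha,\tau})^d+o(1)\right]=(\mathcal M+o(1))\left(\frac m\alpha\right)^d.$$

A subspace as in (a) contributes at least $m/(m+1)$ times its dimension to this trace. That proves (a).

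For (b), take the span of the eigenvectors with $\beta_j\ge1/m$. The remaining eigenvalues contribute $O(m^{d-1})$ to the trace, so this span has the required dimension. On it we have $\|f\|_Y^2\le m\|f\|_\Sigma^2$. The Bernstein–Markov property then supplies $B_m$. ∎

## 5. THE NUMBER OF IMAGINARY RESONANCES

By Proposition 3.2, it remains to count the singular values of $E_K$ on functions of one parity. For the upper bound we replace far fields by their Taylor polynomials. For the lower bound we construct a source for each polynomial, and this is where convexity is essential.

**Theorem 5.1** *Let $K$ be a symmetric convex body, and let $\kappa=\kappa(\sigma)>0$ satisfy $\log\kappa=o(\sigma)$. Restrict $E_K$ either to the even functions or to the odd functions. In either case, the number of its singular values that are at least $\kappa$ is $(\mathcal C(K)+o(1))\,\sigma^d$.*

PROOF: Call this number $\mathcal N$. It is the largest dimension of a space of functions $\varphi\in L^2(K)$, of the chosen parity, on which
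$$\|\hat\varphi\|_\Sigma\ge\kappa\|\varphi\|.\tag{5.1}$$
Fix $\eta>0$. Once $\alpha$ has been chosen, $m$ denotes the integer of the chosen parity in $(\alpha\sigma-2,\alpha\sigma]$.

*Upper bound.* We apply Section 4 to $K':=(1+\eta)K$, while $r$ and $R$ continue to refer to $K$. Choose $\tau$ as in Proposition 4.1(a), and then let $\alpha:=8Re^\tau$.

Let $\varphi$ belong to a space satisfying (5.1), with $\|\varphi\|=1$. Let $f\in\mathcal P_m$ be the Taylor polynomial of $\hat\varphi$ of degree $m$. For $x\in K$ and $t(\zeta)\le\tau$ we have $|x\cdot\zeta|\le Re^\tau$. Thus, for large $\sigma$,
$$|f-\hat\varphi|\le C\sum_{j>m}\left(\frac{e\sigma Re^\tau}{j}\right)^j\le Ce^{-m}\qquad\text{on }\{t\le\tau\}.$$
We also have $|\hat\varphi|\le Ce^{\sigma H_K}\le Ce^{-\eta r\sigma}e^{\sigma H_{K'}}$. Hence
$$\|f\|_\Sigma\ge\kappa-Ce^{-m},\qquad\|f\|_Y\le C\left(e^{-\eta r\sigma}+e^{-m}\right).$$
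For large $\sigma$, the linear map $\varphi\mapsto f$ is therefore injective, and its range satisfies the hypothesis of Proposition 4.2(a). We conclude that
$$\limsup_{\sigma\to\infty}\sigma^{-d}\mathcal N\le(1+\eta)^d\,\mathcal C(K')=(1+\eta)^{2d}\,\mathcal C(K).$$

*Lower bound.* We now apply Section 4 to $K':=K/(1+\eta)$. Choose $\alpha$ as in Proposition 4.1(b). Then choose $\tau$ so large that $\alpha t\le H_{K'}$ for $t\ge\tau$, which is possible by (4.1).

Let $f$ belong to the subspace in Proposition 4.2(b), with $\|f\|_\Sigma=1$. By (4.3) and $m\le\alpha\sigma$,
$$|f|\le B_m\,e^{\sigma H_{K'}}\qquad\text{on all of }Q.\tag{5.2}$$

Regard $f$ as a homogeneous polynomial, and put $w:=f(-\nabla/\sigma)\,G_\sigma$. Fix an even smooth function $\chi$ that is supported in $K$ and equals $1$ within some distance $2\delta>0$ of $K'$.

Let $x\in\operatorname{supp}\nabla\chi$. Since $K'$ is convex, there is a unit vector $\theta$ with $x\cdot\theta\ge H_{K'}(\theta)+2\delta$. The points $\zeta$ in (2.3) lie on $Q$ and satisfy $H_{K'}(\zeta)=\sqrt{1+|\xi|^2}\,H_{K'}(\theta)$. Applying $f(-\nabla/\sigma)$ to (2.3) inserts the factor $f(\zeta)$ into the integral. Hence (5.2) gives
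$$|w(x)|+|\nabla w(x)|\le CB_m\sigma^{n-1}\int_{\theta^\perp}e^{-2\delta\sigma\sqrt{1+|\xi|^2}}\,d\xi\le CB_m\,e^{-\delta\sigma}.$$

Now define
$$\varphi:=(-\Delta+\sigma^2)\left[(1-\chi)w\right]=2\nabla\chi\cdot\nabla w+(\Delta\chi)\,w.$$
This function depends linearly on $f$, has the parity of $f$, and is supported in $K$. Its norm is at most $CB_me^{-\delta\sigma}$, which is less than $1/\kappa$ for large $\sigma$.

The difference between $\varphi$ and $f(-\nabla/\sigma)\delta_0$, where $\delta_0$ is the Dirac mass, is $-(-\Delta+\sigma^2)(\chi w)$. This distribution annihilates $e^{\sigma x\cdot\zeta}$ for $\zeta\in Q$. Thus $\hat\varphi=f$ on $Q$. The map $f\mapsto\varphi$ is therefore injective, and (5.1) holds on its range. We conclude that
$$\liminf_{\sigma\to\infty}\sigma^{-d}\mathcal N\ge(1+\eta)^{-d}\,\mathcal C(K')=(1+\eta)^{-2d}\,\mathcal C(K).$$
Letting $\eta\to0$ finishes the proof. ∎

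We can now state and prove the main result.

**Theorem 5.2** *Let $n\ge3$ be odd, let $K\subset\mathbb R^n$ be a convex body, and consider any scatterer in $\mathcal A(K)$.*

(a) *If $K$ is symmetric, then*
$$N(\sigma)=\mathcal C(K)\,\sigma^{n-1}+o(\sigma^{n-1}),\qquad\sigma\to\infty.$$

(b) *In general, let $K_1$ and $K_2$ be symmetric convex bodies such that $K$ contains a translate of $K_1$ and is contained in a translate of $K_2$. Then*
$$\mathcal C(K_1)\le\liminf_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\limsup_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\mathcal C(K_2).$$

(c) *For a potential, all but finitely many imaginary resonances are eligible if $s=-1$, and all but finitely many are ineligible if $s=+1$.*

PROOF: Fix $\rho\in(0,1)$. Parts (a) and (b) of Proposition 3.2 give
$$n_{\rho K_1}(\sigma,C)-C\le N(\sigma)\le n_{K_2/\rho}(\sigma,C^{-1}\sigma^{-n/2})+C.$$
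The space $\ker(J_s-1)$ consists either of the even functions or of the odd functions. By Proposition 3.2(c) and Theorem 5.1, the outer members divided by $\sigma^d$ tend to $\rho^d\mathcal C(K_1)$ and $\rho^{-d}\mathcal C(K_2)$. Letting $\rho\to1$ proves (b), and (a) is the case $K_1=K_2=K$. Since $X'=sP'$, part (c) follows from Theorem 3.1(b). ∎

## 6. EXPLICIT EXAMPLES

We first check the normalization of $\mathcal C$ against the one case that was known.

**Example 6.1** Let $K$ be the ball of radius $R$, so that $H_K=R\cosh t$. Let $t_0=1.19967\ldots$ solve $t\tanh t=1$. The tangent line to $\cosh t$ at $t_0$ is $t\sinh t_0$, and hence $U_K\ge Rt\sinh t_0$. Applying (4.2) with $\tau=t_0$ gives equality on $\{t\le t_0\}$.

By (4.2), the function $t$ is the extremal weight of the real projective space in $\mathbb P^d$. Its Monge–Ampère measure is a probability measure on that set, and so $\int_\Sigma(dd^ct)^d=2$. Therefore
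$$\mathcal C(K)=\frac{(R\sinh t_0)^{n-1}}{(n-1)!},\qquad\frac1{\sinh t_0}=0.66274\ldots$$
This is the constant in (1.1). By monotonicity, $0<\mathcal C(K)<\infty$ for every symmetric convex body.

The next example shows how far the bounds in (1.1) can be from the true value.

**Example 6.2** Let $K\subset\mathbb R^3$ be the box with half sides $a_1\ge a_2\ge a_3>0$. We show that
$$C^{-1}\frac{a_1^2}{\Lambda}\le\mathcal C(K)\le C\,\frac{a_1^2}{\Lambda},\qquad\Lambda:=\log\frac{ea_1}{a_2},\tag{6.1}$$
with an absolute constant $C$. By scaling we may take $a_1=1$, and we write $a=a_2$. By Theorem 5.1, the operator $E_K$ has $(2\,\mathcal C(K)+o(1))\sigma^2$ singular values that are at least $1$.

For the upper bound, replace $e^{\sigma x_1\omega_1}$ by its Taylor polynomial of degree $m_1=\lceil22\sigma\rceil$. Replace $e^{\sigma(x_2\omega_2+x_3\omega_3)}$ by its Taylor polynomial of degree $m_2=\lceil22\sigma/\Lambda\rceil$. Since $a\Lambda\le2e^{-\Lambda/2}$, the second remainder is at most
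$$\sum_{j>m_2}\left(\frac{2ea\sigma}{j}\right)^j\le\sum_{j>m_2}\left(\frac{e^{-\Lambda/2}}2\right)^j\le e^{-11\sigma}.$$
The first remainder obeys the same bound, and both exponentials are at most $e^{2\sigma}$. The kernel of $E_K$ thus changes by $o(1)$ uniformly.

Using $\omega_3^2=1-\omega_1^2-\omega_2^2$, we see that the new kernel has rank at most $2(m_1+m_2+1)(m_2+1)$. This proves the upper bound in (6.1).

For the lower bound, let $m_1=\lfloor c\sigma\rfloor$ and $m_2=\lfloor c\sigma/\Lambda\rfloor$, where $0<c\le1/4$. Let $\chi\ge0$ be a smooth radial function of integral $1$ supported in $|x|\le a_3/4$. Consider the sources
$$\varphi(x)=\sum_{j=0}^{m_1}\sum_{l=0}^{m_2}c_{jl}\,\chi(x-x_{jl}),\qquad x_{jl}=\left(\frac12+\frac j\sigma,\ \frac{al}\sigma,\ 0\right).$$
They are supported in $K$. On $\Sigma$ we have $\hat\chi\ge1$ and
$$\hat\varphi(\omega)=\hat\chi(\omega)\,e^{\sigma\omega_1/2}\sum_{j,l}c_{jl}\,z_1^jz_2^l,\qquad z_1=e^{\omega_1},\quad z_2=e^{a\omega_2}.$$

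On the patch $1/2\le\omega_1\le2/3$, $0\le\omega_2\le1/2$, the variables $z_1$ and $z_2$ range over subintervals of $[1,2]$. The first has fixed length, and the second has length at least $a/2$. On an interval $I\subset[1,2]$ with normalized Lebesgue measure, the absolute values of the coefficients of the orthonormal Legendre polynomial of degree $j$ sum to at most $(C/|I|)^j$. Expanding in these polynomials, we obtain
$$\sum_{j,l}|c_{jl}|\le C^{m_1+1}(C/a)^{m_2}\,e^{-\sigma/4}\,\|\hat\varphi\|_\Sigma\le Ce^{-\sigma/8}\,\|\hat\varphi\|_\Sigma,$$
provided that the absolute constant $c$ is small enough.

For large $\sigma$, we therefore have $\|\hat\varphi\|_\Sigma\ge\|\varphi\|$ on a space of dimension $(m_1+1)(m_2+1)\ge c^2\sigma^2/\Lambda$. This proves the lower bound in (6.1).

The last example determines the size of $N(\sigma)$ for every convex scatterer in three dimensions, whether symmetric or not.

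**Theorem 6.3** *There is an absolute constant $C$ with the following property. Let $K\subset\mathbb R^3$ be a convex body, and let $a_1\ge a_2\ge a_3$ be the semiaxes of the ellipsoid of largest volume contained in $K$. Then every scatterer in $\mathcal A(K)$ satisfies*
$$\frac{C^{-1}a_1^2}{\log(ea_1/a_2)}\le\liminf_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^2}\le\limsup_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^2}\le\frac{C\,a_1^2}{\log(ea_1/a_2)}.$$

PROOF: By John's theorem [11], $K$ is contained in that ellipsoid dilated by the factor $3$ about its center. Hence $K$ lies between two boxes with half sides $a_j/\sqrt3$ and $3a_j$. Apply Theorem 5.2(b) and (6.1). ∎

For a needle of unit length and small radius $a$, the bounds (1.1) place $N(\sigma)/\sigma^2$ between the orders $a^2$ and $1$, and the surface area is of order $a$. The true order is $1/\log(1/a)$.
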